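\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\numberwithin{equation}{section}
\renewcommand\a{\alpha}
\renewcommand\b{\beta}
\renewcommand\d{\delta}
\renewcommand\l{\lambda}
\newcommand\s{\sigma}
\newcommand\e{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\Pin}{\mathrm{Pin}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Eis}{\operatorname{Eis}}
\newcommand{\Gal}{\operatorname{Gal}}

\begin{document}

\title{Residual automorphic forms and the Langlands elements\\ of real Arthur packets}
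\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Each of Arthur's packets is required to contain certain explicit Langlands quotients, and his conjectures predict that these are automorphic. By work of M\oe glin, Kim, Miller, and Hundley--Miller this is known for the unipotent parameters of split real groups. We prove that the Langlands element is automorphic for every Arthur parameter of every quasi-split real reductive group, exceptional groups included. For a discrete parameter it is a local component of a square-integrable residue of a cuspidal Eisenstein series. The cusp form is supplied by a case of functoriality, from tori split by a CM field to arbitrary quasi-split groups, which we deduce from a positivity property of the stable trace formula.

\vspace{.2cm}
\noindent keywords: Arthur's conjectures, automorphic realizations, residual Eisenstein series, endoscopy, Hecke characters, unitary dual.
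\end{abstract}

\section{Introduction}\label{sec:intro}

A holomorphic newform $f$ of trivial character gives an Eisenstein series on $PGSp(4)$, induced from the Siegel parabolic. If $L(\frac12,f)\neq0$, this series has a pole at $s=\frac12$ with a square-integrable residue, a representation of Saito--Kurokawa type. Its archimedean component is a nontempered representation of $PGSp(4,\R)$, which the $L^2$ inner product makes unitary. The construction needs three things: a cusp form with a prescribed component at infinity, a nonzero central value, and a residue in $L^2$. We show that all three can be provided for the Langlands element of any Arthur parameter of any quasi-split real group.

We recall the conjecture \cite{A84,A89u}. Let $G$ be a quasi-split connected reductive group over $\R$. An Arthur parameter is an $L$-homomorphism
$$\psi:W_\R\times SL(2,\C)\longrightarrow{}^LG$$
which is bounded on $W_\R$ and algebraic on $SL(2,\C)$. It is {\em discrete} if its centralizer in $\fg^\vee$ is central. Let $\fc\subset\fg^\vee$ be the centralizer of $\psi(W_\R)$. It contains the triple $(e,h,e^*)$ defined by the $SL(2,\C)$. Choose a Cartan subalgebra $\fa^\vee$ of $\fc$ containing $h$. The centralizer of $\fa^\vee$ in ${}^LG$ is the $L$-group of a Levi subgroup $M$, for which $\psi|_{W_\R}$ is a discrete series parameter, and $\fa^\vee=\fa_{M,\C}^*$. Put $\l_0=h/2$, and let $P$ be a parabolic subgroup with Levi component $M$ whose closed positive chamber contains $\l_0$.

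By a {\em Langlands element} for $\psi$ we mean an irreducible quotient of
\begin{equation}\label{standard}
\Ind_{P(\R)}^{G(\R)}(\s_0\otimes e^{\l_0}),
\end{equation}
where $\s_0$ is a generic member of the discrete series $L$-packet of $\psi|_{W_\R}$. These representations lie in the $L$-packet that Arthur attaches to $\psi$. They include its base point relative to any Whittaker datum, and they exhaust it when $M$ is a torus. Arthur's conjectures predict that they are unitary, and indeed that they are local components of automorphic representations in the $L^2$ spectrum.

If $G$ is split and $\psi$ is unipotent (trivial on $\C^\times$), then $M$ is a torus and one can use Borel Eisenstein series. In general one needs a cusp form on $M$ with component $\s_0$. An arbitrary one will not do: the required poles exist only if its global parameter commutes with the $SL(2,\C)$, so it has to be a functorial lift from a small subgroup of ${}^LM$. We obtain it by lifting a single Hecke character.

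Throughout the paper
$$F=\Q(\sqrt3,\sqrt5),\qquad E=F(\sqrt{-1}),$$
$\A$ is the ring of adeles of $F$, $v_0$ is a real place of $F$, and $U$ is the set of the other three real places. The extension $E/F$ is unramified at all finite places, because $\Q(\zeta_{12})/\Q(\sqrt3)$ is. Identifying $\Gal(E/F)$ with $\Gal(\C/\R)$, we extend $G$ and $M$ to quasi-split groups over $F$ with the same $L$-groups. A split group thus extends to the Chevalley group.

\begin{thm}\label{main}
Let $G$ be a quasi-split connected reductive group over $\R$, let $\psi$ be a discrete Arthur parameter, and let $\pi$ be a Langlands element for $\psi$. Then $\pi$ is the component at $v_0$ of an irreducible representation in the discrete spectrum of $G(F)\backslash G(\A)$, with unitary central character. This representation is spanned by residues at $\l_0$ of Eisenstein series induced from cusp forms on $M(\A)$.
\end{thm}

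\noindent For $\psi$ trivial on $W_\R$ and $G$ split, the existence of such a realization is due to M\oe glin \cite{Moeglin} for classical groups, Kim \cite{Kim} for $G_2$, and Miller \cite{Miller} for $F_4$, $E_6$, $E_7$ and $E_8$. Uniform treatments of this spherical case are given in \cite{KO,Hegde}; see also \cite{DHO}. Hundley and Miller \cite{HM} handled all unipotent parameters of split real groups. For symplectic and orthogonal groups much more follows from the endoscopic classification \cite{A13}, which has no counterpart for the larger exceptional groups. The tempered case of Theorem~\ref{main} is classical, by limit multiplicities.

Parameters which are not discrete reduce to discrete ones.

\begin{cor}\label{cor}
Let $\psi$ be any Arthur parameter of a quasi-split real reductive group $G$. Every Langlands element for $\psi$ is the component at $v_0$ of a summand of a representation unitarily induced from the discrete automorphic spectrum of a Levi subgroup. In particular it is automorphic and unitary.
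\end{cor}

\begin{proof}
The centralizer in ${}^LG$ of a maximal torus of the centralizer of $\psi$ is the $L$-group of a Levi subgroup $G_1$, for which $\psi$ is discrete. We may assume $M\subset G_1$. Choose a parabolic subgroup $Q$ with Levi component $G_1$. Let $P_1,P_2\subset Q$ be the parabolic subgroups with Levi component $M$ that meet $G_1$ in $P\cap G_1$ and $\bar P\cap G_1$.

A Langlands element $\pi$ is a summand of the image of the normalized intertwining operator
$$R_{\bar P|P}(\l_0)=R_{\bar P|P_2}(\l_0)\,R_{P_2|P_1}(\l_0)\,R_{P_1|P}(\l_0).$$
Each factor reverses only roots of $P$, and so is holomorphic at $\l_0$. The image of the middle factor is induced from a sum of Langlands elements for $G_1$. Hence $\pi$ is a constituent of $\Ind_Q^G\pi_1$ for one of them, $\pi_1$. Apply Theorem~\ref{main} to $\pi_1$ and induce.
\end{proof}

The unitarity of all real Arthur packets was recently established by Adams, Ionov, Mason-Brown and Vogan \cite{AIMV}, by a local reduction to previously known unipotent cases. The new assertion in Corollary~\ref{cor} is automorphy, although it also gives a proof of unitarity for Langlands elements that uses no computer. We do not treat the other members of Arthur's packets, or groups that are not quasi-split.

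Section~\ref{sec:residue} constructs the residue, given the cusp form and the central values. Section~\ref{sec:cusp} constructs the cusp form; its main result, Theorem~\ref{transfer}, is a case of Langlands functoriality with control at every place. Section~\ref{sec:central} deals with the central values and completes the proof.

\section{The constant term and a square-integrable residue}\label{sec:residue}

From now on $\psi$ is discrete. Since $\R_{>0}$ is central in $W_\R$, its image under $\psi$ is central in $G^\vee$. After twisting by a unitary character of $G(\R)$ that comes from $i\fa_G^*$, and hence extends to an automorphic character, we may assume this image is trivial. Then $\psi|_{W_\R}$ factors through
$$\Pin=W_\R/\R_{>0}=U(1)\cup jU(1),$$
the normalizer of the diagonal torus in $SU(2)$.

Let $\e$ be the quadratic character of $E/F$. We call a unitary Hecke character $\eta$ of $E$ {\em admissible} if it is unramified at the finite places that do not split in $E$, and
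\begin{equation}\label{admissible}
\eta|_{\A^\times}=\e,\qquad \eta_{v_0}(z)=z/|z|,\qquad \eta_u(z)=(z/|z|)^{\pm3}\quad(u\in U).
\end{equation}
The induced representation $r_\eta$ of $W_F$ has determinant one and takes values in $\Pin$, compatibly with the maps onto $\Gal(E/F)$. We obtain a global parameter
$$\phi=\psi\circ r_\eta:W_F\longrightarrow{}^LM .$$
Its localization at $v_0$ is $\psi|_{W_\R}$, and its localization at each $u\in U$ has the same image. At a finite place $\phi_v$ is the parameter of a unitary principal series: it has values in a torus if $v$ splits in $E$, and it is unramified otherwise.

For a nonzero weight $\b$ of $\fa^\vee$ on $\fg^\vee$, let $\rho_\b$ be the representation of $W_F$ on the weight space. It is a sum of copies of $1$, $\e$ and $\Ind\eta^n$ with $n\ge1$. So it is self-dual, and its completed $L$-function is a product of Hecke $L$-functions. Let $\Phi$ be the root system of $\fc$. The trivial representation occurs once in $\rho_\b$ if $\b\in\Phi$, and not at all otherwise. Write $\Phi_i=\{\a\in\Phi\mid\a(\l_0)=i\}$, and $\fc_i$ for the $i$-eigenspace of $\l_0$ on $\fc$. Thus $e\in\fc_1$.

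\begin{prop}\label{residue}
Let $\eta$ be admissible, and suppose that:
\begin{enumerate}
\item[(i)] there is a unitary cuspidal representation $\s$ of $M(\A)$ with $\s_{v_0}=\s_0$, with $\s_u$ in the $L$-packet of $\phi_u$ for $u\in U$, and with $\s_v$ a constituent of the principal series of parameter $\phi_v$ for each finite $v$;
\item[(ii)] $L(\frac12,\rho_\b)\neq0$ whenever $\b(\l_0)=\frac12$.
\end{enumerate}
Then the conclusion of Theorem~\ref{main} holds for every irreducible quotient $\pi$ of (\ref{standard}).
\end{prop}

The proof occupies the rest of this section. Let $\mathcal P(M)$ be the set of parabolic subgroups with Levi component $M$. For $Q\in\mathcal P(M)$ let $\Sigma_Q$ be the set of weights of $\fa^\vee$ on the nilradical of the dual parabolic. Let $V$ be the space of $K$-finite vectors, in the compact picture, of the representation induced from $P$ and the $\s$-isotypic space of cusp forms.

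For $f\in V$, the Eisenstein series $\Eis(f,\l)$ has constant term
\begin{equation}\label{CT}
\Eis(f,\l)_Q=\sum_{w\in W(M)}M_{Q|P}(w,\l)f
\end{equation}
along $Q\in\mathcal P(M)$. The term indexed by $w$ is the $w$-translate of $M_{w^{-1}Q|P}(\l)f$, and these terms account for all the cuspidal exponents \cite[II.1.7]{MW}. We have
\begin{equation}\label{normalize}
M_{Q|P}(\l)=\prod_{\b\in\Sigma_P\setminus\Sigma_Q}\frac{L(\b(\l),\rho_\b)}{\epsilon(\b(\l),\rho_\b)\,L(1+\b(\l),\rho_\b)}\ \cdot\ \bigotimes_vR_{Q|P,v}(\l).
\end{equation}
Every $\s_v$ is tempered, so the normalized operators $R_{Q|P,v}(\l)$ are holomorphic at $\l_0$. The image of $R_{\bar P|P,v}(\l_0)$ is the direct sum of the irreducible quotients of the standard module. See \cite[Theorem 2.1]{A89i}; at finite places the operators are restrictions of those for the principal series.

For $\b\in\Sigma_P$ the number $\b(\l_0)$ is a nonnegative half-integer. The ratio $L(s,\rho_\b)/L(1+s,\rho_\b)$ has a simple pole at $s=1$ if $\b\in\Phi$. Apart from this it is holomorphic and nonzero at $s=\b(\l_0)$, by Hecke's theory and (ii). Put
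$$p(\l)=\prod_{\a\in\Phi_1}(\a(\l)-1),\qquad p_Q(\l)=\prod_{\a\in\Phi_1\cap\Sigma_Q}(\a(\l)-1).$$
Then
\begin{equation}\label{divisible}
p(\l)M_{Q|P}(\l)\ \text{ is $p_Q(\l)$ times an operator holomorphic at $\l_0$.}
\end{equation}
Moreover $N(\l):=p(\l)M_{\bar P|P}(\l)$ takes at $\l_0$ the value $\bigotimes_vR_{\bar P|P,v}(\l_0)$, up to a nonzero scalar. The function $p(\l)\Eis(f,\l)$ is holomorphic at $\l_0$, since its constant terms are \cite[I.4.10]{MW}.

Let $\mathcal O$ be the ring of holomorphic germs at $\l_0$, and $W_0$ the Weyl group of $\Phi_0$. Let $I\subset\mathcal O$ be the ideal generated by the $W_0$-invariant germs that vanish at $\l_0$. Define
$$\partial g=\Big(\prod_{\a\in\Phi_0^+}\a(\l)^{-1}\sum_{w\in W_0}\operatorname{sgn}(w)\,g(w\l)\Big)\Big|_{\l=\l_0}.$$
By the theorems of Chevalley and Borel, $\mathcal O/I$ is the regular representation of $W_0$, and it is the cohomology ring of the flag variety of $\fc_0$. The functional $\partial$ is integration over that variety. In particular $\partial$ kills $I$, and the pairing $\partial(gg')$ on $\mathcal O/I$ is perfect. For $f\in\mathcal O\otimes V$ we define the residue
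\begin{equation}\label{defres}
\mathcal R(f)=\partial\big(p(\l)\Eis(f(\l),\l)\big),
\end{equation}
which is an automorphic form on $G(\A)$.

The next lemma adapts the geometric point of view of Kazhdan and Okounkov \cite{KO}. Compare also Hegde's regularization of the spherical Borel series \cite{Hegde}.

\begin{lem}\label{L2}
The form $\mathcal R(f)$ is square-integrable modulo the center.
\end{lem}

\begin{proof}
By (\ref{CT}) and (\ref{divisible}), the cuspidal exponents of $\mathcal R(f)$ are, up to conjugacy, among the pairs $(Q,\l_0)$ with $Q\in\mathcal P(M)$ and $p_Q\notin I$. By Langlands' criterion \cite[I.4.11]{MW} it suffices to show that for such a $Q$,
\begin{equation}\label{negative}
\langle\l_0,\varpi^\vee\rangle<0\quad\text{for every fundamental coweight $\varpi^\vee$ of $Q$.}
\end{equation}

Let $C$ and $C_0$ be the connected groups with Lie algebras $\fc$ and $\fc_0$. Choose a maximal compact subgroup of $C$ containing $\psi(SU(2))$, and let $y\mapsto y^*$ be the corresponding adjoint on $\fc$. We may assume that it preserves $\fa^\vee$. Let $B_0\subset C_0$ be the Borel subgroup with roots $\Phi_0\setminus\Sigma_Q$. It preserves the span $\mathfrak v$ of the root spaces for $\Phi_1\setminus\Sigma_Q$.

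The vector bundle $C_0\times_{B_0}(\fc_1/\mathfrak v)$ has top Chern class $\pm p_Q$, which is nonzero in $\mathcal O/I$. So the section of this bundle defined by $e$ has a zero. By the Iwasawa decomposition, $e'=\operatorname{Ad}(k)e$ lies in $\mathfrak v$ for some $k$ in the maximal compact subgroup of $C_0$. We still have $[e',e'^*]=h$.

The Killing form of $\fg^\vee$ identifies $\varpi^\vee$ with a nonzero real element $x$ of $\fa^\vee\cap[\fg^\vee,\fg^\vee]$, and $\b(x)\ge0$ for all $\b\in\Sigma_Q$. Decomposing $e'$ into root components gives
$$2\langle\l_0,\varpi^\vee\rangle=([e',e'^*],x)=([x,e'],e'^*)=\sum_{\a\in\Phi_1\setminus\Sigma_Q}\a(x)\,\|e'_\a\|^2\ \le\ 0 .$$
If equality held, $x$ would commute with $e'$ and $h$. Then $\operatorname{Ad}(k)^{-1}x$ would centralize $\psi$, which is impossible because $\psi$ is discrete. This proves (\ref{negative}).
\end{proof}

By Vogan's theory of minimal $K$-types \cite{Vogan}, $\pi$ contains a $K_{v_0}$-type $\kappa$ which occurs in no other irreducible quotient of (\ref{standard}). Let $V_\kappa\subset V$ be the $\kappa$-isotypic subspace. Then $N(\l_0)$ is nonzero on $V_\kappa$.

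\begin{lem}\label{nonzero}
We have $\mathcal R(f)\neq0$ for some $f\in\mathcal O\otimes V_\kappa$.
\end{lem}

\begin{proof}
Let $\Gamma$ be the group of $w\in W(M)$ with $w\l_0=\l_0$ and $w\s\cong\s$. It lies in the Weyl group of the Levi subgroup $M'$ that centralizes $\l_0$. For $w\in\Gamma$ the operator $M(w,\l)=M_{P|P}(w,\l)$ on $V$ is therefore holomorphic at $\l_0$.

Fix $u\in U$. The Plancherel density of $\s_u$ for a root of $M$ vanishes at the origin exactly when a corresponding factor $L_u(s,\rho_\b)$ has a pole at $s=0$. This happens exactly when $\rho_\b$ has an invariant vector under $W_{F_u}$. Since $\phi_u$ has the same image as $\phi$, the condition is $\b\in\Phi$. It follows that $\Gamma$ preserves $\Phi$, and hence $p$ and $I$.

The theorem of Knapp and Stein \cite{KnSt} now describes the self-intertwining operators of $\Ind_M^{M'}\s_u$ attached to $w\in\Gamma$. Those with $w\in W_0$ are scalars, and those attached to distinct cosets of $\Gamma\cap W_0$ are linearly independent. This independence survives induction to $G$ and composition with $R_{\bar P|P,u}(\l_0)$. Indeed, the latter operator is nonzero on the standard module induced from each irreducible summand of $\Ind_M^{M'}\s_u$.

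Suppose the lemma is false, and let $f_0\in V_\kappa$. The terms of (\ref{CT}) for $Q=\bar P$ that are $\s$-isotypic and have exponent tending to $\l_0$ are those with $w\in\Gamma$. Apply $\mathcal R$ to $gf_0$ for all $g\in\mathcal O$. Since the pairing on $\mathcal O/I$ is perfect, we get
$$\sum_{w\in\Gamma}e^{\langle w\l-\l_0,X\rangle}N(w\l)M(w,\l)f_0\ \in\ I\otimes V\qquad\text{for all }X\in\fa_M .$$
Differentiating in $X$, we may replace the exponential by $q(w\l)$, where $q$ is any homogeneous polynomial in $\l-\l_0$. The ideal $I$ is homogeneous, so the terms of lowest degree give
\begin{equation}\label{leading}
\sum_{w\in\Gamma}(q\circ w)\otimes N(\l_0)M(w,\l_0)=0\quad\text{in }(\mathcal O/I)\otimes\operatorname{Hom}(V_\kappa,V).
\end{equation}
By linearity this holds for every $q\in\mathcal O/I$.

Each operator in (\ref{leading}) is the tensor product of its component at $u$ and an operator at the other places. By the linear independence above, the part of the sum over $\Gamma\cap W_0$ vanishes separately. Now choose $q$ whose $W_0$-translates form a basis of $\mathcal O/I$. The term $w=1$ must then vanish. This says that $N(\l_0)=0$ on $V_\kappa$, a contradiction.
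\end{proof}

\begin{proof}[Proof of Proposition~\ref{residue}]
The map $\mathcal R$ is a homomorphism of modules for the global Hecke algebra, and it factors through $(\mathcal O/I)\otimes V$. This module is a finite successive extension of copies of $\Ind_P^G(\s\otimes e^{\l_0})$. The image of $\mathcal R$ is semisimple by Lemma~\ref{L2}. So each irreducible summand of the image is a quotient of $\Ind_P^G(\s\otimes e^{\l_0})$, and its component at $v_0$ is an irreducible quotient of (\ref{standard}). By Lemma~\ref{nonzero} one of these components contains $\kappa$. That component is $\pi$.
\end{proof}

\section{Cusp forms from the stable trace formula}\label{sec:cusp}

We call a discrete series parameter of a real group {\em very regular} if its infinitesimal character $\Lambda$ satisfies $|\langle\Lambda,\a^\vee\rangle|\ge2$ for every root $\a$. By a theorem of Salamanca-Riba \cite{SR}, an irreducible unitary representation with the infinitesimal character of a discrete series representation is an $A_{\mathfrak q}(\l)$. If the parameter is very regular, or if the representation is generic, then $\mathfrak q$ is a Borel subalgebra. In either case the representation belongs to the discrete series.

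In this section $M$ and $\phi$ are general.

\begin{thm}\label{transfer}
Let $M$ be a quasi-split connected reductive group over $F$ which splits over $E$. Let $\phi:W_F\to{}^LM$ be a bounded parameter such that:
\begin{enumerate}
\item[(a)] $\phi(W_E)\subset T^\vee\times W_E$ for a maximal torus $T^\vee$ of $M^\vee$;
\item[(b)] $\phi_v$ is a discrete series parameter at every real place, and is very regular for $v\in U$;
\item[(c)] at each finite place that does not split in $E$, the inertia group acts through the center of $M^\vee$.
\end{enumerate}
Then there is a unitary cuspidal representation $\s$ of $M(\A)$ such that $\s_v$ is a generic member of the $L$-packet of $\phi_v$ at each real place, and a constituent of the principal series of parameter $\phi_v$ at each finite place. The generic member $\s_{v_0}$ may be prescribed.
\end{thm}

We shall reach $M$ from a torus by repeated endoscopic transfer. The difficulty is that the stable trace formula contains terms about which nothing is known, and these might cancel the term being transferred. We avoid this by counting automorphic representations in such a way that every term is nonnegative. The model is the multiplicity formula of Labesse and Langlands for $SL(2)$ \cite{LL}. Positivity is also central to Arthur's treatment of the classical groups \cite{A13}.

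\paragraph{The multiplicities.}
Fix a finite nonempty set $S$ of finite places that split in $E$, outside which the inertia groups act through the center. We consider triples $(M,Z,\zeta)$ of the following kind.
\begin{itemize}
\item $M$ is a quasi-split group over $F$, split at $S$ and unramified at every finite place.
\item $Z$ is a central torus such that $M/Z$ has anisotropic center at each place of $U$.
\item $\zeta$ is a unitary character of $Z(F)\backslash Z(\A)$.
\end{itemize}
All automorphic representations are required to have central character $\zeta$ on $Z(\A)$.

The different of $F$ is generated by $2\sqrt{15}$. Hence there is a character of $\A/F$ whose local conductors at finite places are all trivial. Together with a pinning of $M$ it determines a Whittaker datum, and compatible hyperspecial subgroups $K_v$. We normalize transfer factors by this Whittaker datum, and on pure inner twists as in \cite{Kaletha}. The product of the local factors is then the canonical adelic factor.

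A {\em datum} $c=(c_v)$ for $M$ consists of the following objects. Each comes with a multiplicity $\ell(c_v,\pi_v)\ge0$ for irreducible $\pi_v$, which we extend by linearity.
\begin{itemize}
\item For $u\in U$, a very regular discrete series parameter. We set $\ell=1$ on the member of its packet which is generic for our Whittaker datum, and $\ell=0$ otherwise.
\item At $v_0$, an infinitesimal character. If $\pi_{v_0}$ has this infinitesimal character, $\ell$ is the dimension of its space of continuous Whittaker functionals. Otherwise $\ell=0$.
\item For $v\in S$, a Weyl orbit of characters of the split maximal torus $T_0(F_v)$. Here $\ell$ is the number of exponents of the normalized Jacquet module that lie in the orbit, with multiplicity.
\item For the other finite $v$, a parameter with central inertia, unramified for almost all $v$. It is the twist of an unramified parameter by a character of $M(F_v)$. We set $\ell=1$ on the same twist of the corresponding $K_v$-spherical representation, and $\ell=0$ otherwise.
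\end{itemize}
Let $m(\pi)$ denote multiplicity in the discrete spectrum, and define
$$m(M,c)=\sum_\pi m(\pi)\prod_v\ell(c_v,\pi_v).$$

Fix $u_1\in U$. Let $\mathcal S$ be the quotient of the centralizer of $c_{u_1}$ by the Galois-invariant part of the center of $M^\vee$. The characters $\d$ of the finite abelian group $\mathcal S$ index the members of the packet of $c_{u_1}$ on the pure inner twists that come from $H^1(F_{u_1},M_{\rm sc})$ \cite{Shelstad}. The trivial character indexes the generic member.

Since $H^1(F,M_{\rm sc})=\prod_{v|\infty}H^1(F_v,M_{\rm sc})$, each $\d$ lives on a global twist $M^\d$ which is trivial away from $u_1$. Define $m(M,c,\d)$ in the same way as $m(M,c)$, but on $M^\d$ and with the condition $\pi_{u_1}=\d$ at $u_1$. Put
$$s(M,c)=|\mathcal S|^{-1}\sum_\d m(M,c,\d).$$
The trivial character contributes $m(M,c)$ to this sum. Therefore
\begin{equation}\label{positive}
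s(M,c)\ge0,\qquad\text{and}\qquad m(M,c)>0\ \Longrightarrow\ s(M,c)>0 .
\end{equation}

Let $H$ be an elliptic endoscopic datum for $M$ which is elliptic at $U$, split at $S$, and unramified at all finite places. Choose a $z$-extension $H_1$ with the same splitting field, and a bounded $L$-embedding of the datum into ${}^LH_1$ \cite[\S2.2]{KS}. With the preimage of $Z$ and the character prescribed by the transfer factors, $H_1$ is again a triple of the above kind. A datum $c'$ for $H_1$ with the appropriate central character transfers to a datum $c$ for $M$. We write $c'\mapsto c$.

\begin{prop}\label{formula}
There are constants $a(H,c')>0$ such that
$$m(M,c)=\sum_H\ \sum_{c'\mapsto c}a(H,c')\,s(H_1,c').$$
\end{prop}

\begin{proof}
We use test functions $f=\prod f_v$, transforming by $\zeta^{-1}$, of the following kind. The function $f_{v_0}$ is any $K$-finite function. For $u\in U$, $f_u$ is a pseudocoefficient of the generic member of $c_u$. For $v\in S$, $f_v$ is supported on strongly regular elements conjugate into $T_0(F_v)$. The remaining $f_v$ are spherical, twisted by the character attached to $c_v$.

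\smallskip\noindent{\em The trace formula.}
The function $f$ is cuspidal at two places and has regular support at one. So only strongly regular elliptic terms occur on the geometric side of the invariant trace formula \cite[Theorem 7.1]{A88}. The spectral side is
$$T^M(f)=\sum_\pi m(\pi)\operatorname{tr}\pi(f).$$
The other terms of its discrete part have singular infinitesimal character and are killed by $f_u$ \cite[\S3]{A89L}. The sum converges absolutely \cite{Muller}. By very regularity, $\operatorname{tr}\pi_u(f_u)=\ell(c_u,\pi_u)$ for unitary $\pi_u$.

The stabilization of the strongly regular elliptic terms \cite[\S6.4]{KS} is unconditional, by the transfer theorem and the fundamental lemma \cite{Wald,Ngo}. It gives
\begin{equation}\label{stabilization}
T^M(f)=\sum_H\iota(M,H)\,S^{H_1}(f^{H_1}),
\end{equation}
where $\iota(M,H)>0$, $\iota(M,M)=1$, and $S^{H_1}$ is the stable strongly regular elliptic sum. The transfer $f^{H_1}$ vanishes unless $H$ is elliptic at $U$, split at $S$, and unramified elsewhere \cite[Proposition 7.5]{Kottwitz}. So only finitely many $H$ contribute, and they are of the kind considered above.

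\smallskip\noindent{\em The stable terms.}
Formula (\ref{stabilization}) holds equally for $M^\d$, with a pseudocoefficient $f_\d$ of $\d$ at $u_1$. By Shelstad's character identities \cite{Shelstad},
\begin{equation}\label{pseudo}
f_\d^{H_1}=\sum_{c'_{u_1}\mapsto c_{u_1}}\d(t_{c'_{u_1}})\,f_{c'_{u_1}} .
\end{equation}
Here $f_{c'_{u_1}}$ is a pseudocoefficient of the generic member of $c'_{u_1}$, and $t_{c'_{u_1}}\in\mathcal S$ is the image of the semisimple element of the datum $H$. This image is nontrivial unless $H=M$. Summing over $\d$ therefore removes all the proper endoscopic terms:
\begin{equation}\label{stablepart}
S^M(f)=|\mathcal S|^{-1}\sum_\d T^{M^\d}(f_\d\otimes f^{u_1}).
\end{equation}

Now use (\ref{pseudo}) with trivial $\d$ at each place of $U$, so that all its coefficients are $1$. At the finite places outside $S$ use the fundamental lemma for the spherical Hecke algebra \cite{Hales}. It holds with constant $1$, because the Whittaker datum is unramified. We find that $f^{H_1}$ is a sum of test functions of our kind on $H_1$. We may thus apply (\ref{stablepart}) to every term of (\ref{stabilization}). The result is an identity between absolutely convergent sums of characters, in which all the multiplicities are nonnegative.

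\smallskip\noindent{\em Separating the data.}
We apply the functionals $\ell(c_v,\cdot)$ to this identity. Arthur's multipliers at $v_0$ are compatible with transfer. By the standard argument \cite[\S7]{A02}, the identity holds separately for each infinitesimal character at $v_0$, and each isotypic part of $S^{H_1}$ is stable.

At $v\in S$, take $f_v$ whose orbital integrals are supported on the conjugates of a single coset $t\,T_0(O_v)$, with $t$ strictly dominant, and transform by a fixed character of $T_0(O_v)$. By Casselman's theorem \cite{Casselman}, $\operatorname{tr}\pi_v(f_v)$ is a fixed multiple of the sum of the values at $t$ of those exponents of $\pi_v$ which restrict to that character. Only finitely many Bernstein components contribute, so all our sums are now finite.

On $T_0(F_v)$ the normalized transfer factor is simply the character coming from the $L$-embedding. The exponents of a transferred character are therefore the $W/W_H$-translates of the exponents on $H_1$, where $W$ and $W_H$ are the Weyl groups. Distinct characters of $T_0(F_v)$ are linearly independent on the strictly dominant elements. Hence we can extract $\ell(c_v,\cdot)$, and on $H_1$ it becomes $|W/W_H|\sum_{c'_v\mapsto c_v}\ell(c'_v,\cdot)$.

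At the other finite places, linear independence of the characters of the spherical Hecke algebra lets us extract $\ell(c_v,\cdot)$. On $H_1$ it becomes $\sum_{c'_v\mapsto c_v}\ell(c'_v,\cdot)$.

What remains expresses a virtual character of $M(F_{v_0})$ as a sum of transfers of stable virtual characters of the groups $H_1(F_{v_0})$. The Whittaker dimension is additive on representations of finite length \cite{CHM}. Stable virtual characters are spanned by the sums of the standard modules of a single $L$-parameter, and each such sum has Whittaker dimension $1$. Its transfer also has Whittaker dimension $1$, since the generic standard module occurs with coefficient $1$. For tempered parameters this is \cite[Theorem 11.5]{Shelstad}, and the general case follows by parabolic induction. So $\ell(c_{v_0},\cdot)$ becomes $\sum_{c'_{v_0}\mapsto c_{v_0}}\ell(c'_{v_0},\cdot)$ on $H_1$.

Collecting these steps gives the formula, with $a(H,c')=\iota(M,H)|W/W_H|^{|S|}$.
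\end{proof}

\begin{proof}[Proof of Theorem~\ref{transfer}]
The parameter $\phi$ defines a datum $c(\phi)$ and a central character $\zeta$. We show by induction on the number of roots, for any admissible choice of $Z$, that
\begin{equation}\label{claim}
m(M,c(\phi))>0 .
\end{equation}
By (b), $T^\vee$ is the connected centralizer of $\phi(W_E)$. So $\phi(W_F)$ normalizes $T^\vee$ and acts on it through an involution $\gamma$. Again by (b), $\gamma$ is $-1$ on the roots.

Suppose first that $\gamma$ fixes some $t\in T^\vee$ which is not central in $M^\vee$. Let $H^\vee$ be the connected centralizer of $t$. Then $t$ and $H^\vee\phi(W_F)$ define a proper endoscopic datum $H$. It is elliptic at every real place by (b), it splits over $E$ by (a), and it is unramified at the finite places.

The parameter $\phi$ factors through this datum. It gives a parameter $\phi'$ for $H_1$ which again satisfies (a)--(c), with the same set $S$, and $c(\phi')\mapsto c(\phi)$. By induction and (\ref{positive}) we have $s(H_1,c(\phi'))>0$. All the other terms in Proposition~\ref{formula} are nonnegative, so (\ref{claim}) follows.

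Suppose instead that every fixed point of $\gamma$ is central. Then every coroot of $M$ has the form $\a^\vee=(1-\gamma)y_\a$ with $y_\a\in X^*(T^\vee)$. Hence $\langle\b,\a^\vee\rangle=2\langle\b,y_\a\rangle$ is even for all roots $\b$. This forces the root system to be of type $A_1^n$, where $n\ge0$.

The cocharacter $z_\a=(1+\gamma)y_\a=2y_\a-\a^\vee$ is central and defined over $F$, and $z_\a(-1)=\a^\vee(-1)$. So each of the $n$ homomorphisms $SL(2)\to M$ extends to $GL(2)$. We obtain a surjection
$$Z(M)^0\times GL(2)^n\longrightarrow M$$
whose kernel is a split torus. By Hilbert's Theorem 90 it is surjective on local, global and adelic points.

Dually, $\phi$ gives a Hecke character of $Z(M)^0$, and $n$ irreducible two-dimensional representations of $W_F$ induced from $W_E$. The latter correspond to cuspidal representations of $GL(2)$ with the same local parameters \cite[\S12]{JL}. The product of these representations and the Hecke character is trivial on the kernel. It therefore descends to $M(\A)$, and this proves (\ref{claim}).

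Now take $Z=Z(M)^0$ and let $\s$ contribute to (\ref{claim}). Its components away from $v_0$ have the required form by the definition of $\ell$. The component $\s_{v_0}$ is unitary and generic, so it is in the discrete series. It has the same infinitesimal character as $\phi_{v_0}$ and the same character on $Z(\R)$. These determine the $L$-packet, because an elliptic torus of $M(\R)$ is generated by its identity component and $Z(\R)$. By Wallach's theorem \cite{Wallach}, $\s$ is cuspidal.

Finally, $M_{\rm ad}(\R)$ permutes the generic members of the packet transitively, and $M_{\rm ad}(F)$ is dense in it. Conjugating $\s$ by an element of $M_{\rm ad}(F)$, we can make $\s_{v_0}$ any given generic member.
\end{proof}

\section{Central values and the proof of the theorem}\label{sec:central}

We return to the discrete parameter $\psi$ of Section~\ref{sec:residue}. It remains to arrange condition (ii) of Proposition~\ref{residue}. The first lemma shows that only critical central values are involved.

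\begin{lem}\label{parity}
The element $z=\psi(-1,-1)$ is central in $G^\vee$.
\end{lem}

\begin{proof}
We may work in the derived algebra of $\fg^\vee$. Let $\fz$ be the centralizer of $\psi(SL(2,\C))$, and let $\ft\subset\fz$ be the subalgebra fixed by $\psi(U(1))$. Since $\psi$ is discrete, $y=\psi(j)$ acts on $\ft$ by $-1$. So $\ft$ is abelian, and hence it is a Cartan subalgebra of $\fz$.

The centralizer $\fl$ of $\ft$ is a Levi subalgebra with center $\ft$, in which $e$ is distinguished and therefore even. Thus $z$ acts trivially on $\fl$. Choose simple roots so that $\fl$ is standard and $h$ is dominant for $\fl$. We must show that $z$ is trivial on each simple root $\a$ outside $\fl$.

Let $Y$ be the $\ft$-weight space containing the root space of $\a$. It is an irreducible $\fl$-module with lowest weight $\a$, and $z$ acts on it by a scalar. In the weighted diagram of $e$ in $\fl$, every node adjacent to $\a$ has label $2$. In a component of type $A$ all labels are $2$. In any other component, such a node is one of the following:
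\begin{itemize}
\item the first node of $B_k$, $C_k$ or $D_k$;
\item an end node of $B_2$, $B_3$, $C_3$, or $D_k$ with $k\le7$;
\item the end of a longest arm of $E_6$ or $E_7$.
\end{itemize}
These nodes have label $2$ for every distinguished orbit \cite[Chapter 8]{CM}. It follows that the lowest eigenspace of $h$ on $Y$ is a line. So the largest $SL(2,\C)$-constituent $Y_0$ of $Y$ has multiplicity one.

Since $y$ negates $\ft$, the Killing form gives a nondegenerate $SL(2,\C)$-invariant form $(x,yx')$ on $Y$. It is symmetric or alternating according as $y^2=\psi(-1,1)$ acts on $Y$ by $1$ or by $-1$. Its restriction to $Y_0$ is nondegenerate, by multiplicity one. That restriction is symmetric or alternating according as $\psi(1,-1)$ acts on $Y_0$ by $1$ or by $-1$. The two signs therefore agree, and $z$ acts trivially on $Y$.
\end{proof}

If $\b(\l_0)=\frac12$, then $\psi(1,-1)$ acts by $-1$ on the weight space of $\b$. By the lemma, so does $\psi(-1,1)$. Hence $\rho_\b$ is a sum of representations $\Ind\eta^n$ with $n$ odd. The integers $n$ that occur depend only on $\psi$.

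\begin{lem}\label{nonvanishing}
For any finite set $\mathcal N$ of odd positive integers there is an admissible $\eta$ such that $L(\frac12,\eta^n)\neq0$ for all $n\in\mathcal N$.
\end{lem}

\begin{proof}
Admissible characters exist for every choice of the signs in (\ref{admissible}). Indeed, the conditions define a character of
$$\A^\times\cdot E_\infty^\times\cdot\prod_{v\ \rm inert}O_{E_v}^\times ,$$
because the exponents are odd and $\e$ is unramified. This group meets $E^\times$ in $F^\times$, as one sees at a split place, and it has closed image in the idele class group. So the character extends to a Hecke character.

Let $\chi$ be any unitary Hecke character of $E$ with $\chi|_{\A^\times}=\e$ which is unramified at the inert places. We compute its root number using an additive character of $\A_E/E$ that is trivial on $\A$; compare \cite[\S5]{GGP}. The split places contribute $1$. The contribution of an inert place is independent of $\chi$, since $\chi_v$ is the unramified quadratic character. A real place with $\chi_v=(z/|z|)^m$ contributes $\operatorname{sgn}(m)$, up to a sign independent of $\chi$. We can therefore choose the signs in (\ref{admissible}) so that $\eta^n$ has root number $+1$ for every odd $n>0$.

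Let $p$ be an odd prime that splits completely in $E$, and let $\Gamma^-\cong\Z_p^4$ be the anticyclotomic Galois group. We use the following consequence of the theorems of Hida \cite{Hida} and Hsieh \cite[Theorem A]{Hsieh}:
\begin{quote}
If $\chi$ is as above and has root number $+1$, there is a nonzero $\mathcal L_\chi\in\overline{\Z}_p[[\Gamma^-]]$ such that $L(\frac12,\chi\xi)\neq0$ for every finite order character $\xi$ of $\Gamma^-$ with $\mathcal L_\chi(\xi)\neq0$.
\end{quote}
Here $\mathcal L_\chi$ is the anticyclotomic Katz measure for the CM type determined by the signs of the exponents of $\chi$. This CM type is $p$-ordinary because $p$ splits completely. When the exponents are $\pm1$, the cited results say that $\mathcal L_\chi$ has $\mu$-invariant zero. A general $\chi$ differs from such a character, with the same root number, by a character whose $p$-adic avatar factors through $\Gamma^-$. This only translates the measure.

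The function $\xi\mapsto\prod_{n\in\mathcal N}\mathcal L_{\eta^n}(\xi^n)$ is given by a nonzero power series. So it is nonzero at some $\xi$ of finite order. This $\xi$ is trivial on $\A^\times$ and at infinity, and it is unramified outside $p$. Hence $\eta\xi$ is admissible, and it has the required property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemmas~\ref{parity} and~\ref{nonvanishing} there is an admissible $\eta$ satisfying condition (ii) of Proposition~\ref{residue}. We check that $\phi=\psi\circ r_\eta$ satisfies the hypotheses of Theorem~\ref{transfer}.

The group $W_E$ maps into the torus $\psi(U(1))$, which gives (a). At each real place $\phi_v$ has the same image as $\psi|_{W_\R}$, so it is a discrete series parameter for $M$. At the places of $U$ its infinitesimal character is conjugate to $\pm3$ times that of $\s_0$, so it is very regular. This gives (b). Condition (c) holds because $\eta$ and $E/F$ are unramified at the inert places.

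Theorem~\ref{transfer} now provides a cuspidal representation $\s$ with $\s_{v_0}=\s_0$ as in condition (i). Proposition~\ref{residue} completes the proof.
\end{proof}

\end{document}
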